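# Modular identities for multiple elliptic gamma functions and a Kronecker limit formula in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Narukawa proved that a certain product of multiple elliptic gamma functions is the exponential of a Bernoulli polynomial. We extend this in two ways. First, we evaluate every finite product of these functions whose zeros and poles cancel. Second, for a number field with exactly one complex place, we evaluate products that close up only modulo a group of units. The modular identity then acquires one further factor, whose modulus is given by the derivative at $s=0$ of a partial zeta function. This proves, in every degree, a Kronecker limit formula of the form conjectured by Morain. It also gives a version that needs no smoothing.

## 1. Results

### 1.1 Background

Put $e(z)=e^{2\pi iz}$. For $\tau=(\tau_0,\dots,\tau_r)\in(\mathbb C\setminus\mathbb R)^{r+1}$ let $\epsilon=\prod_j\operatorname{sgn}\operatorname{Im}\tau_j$. Let $M(\tau)$ be the set of $m\in\mathbb Z^{r+1}$ with $m_j\ge0$ if $\operatorname{Im}\tau_j>0$ and $m_j<0$ otherwise. Nishizawa's multiple elliptic gamma function [Ni] is
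$$G_r(z|\tau)=\frac{P(z|\tau)}{P(-z|-\tau)},\qquad P(z|\tau)=\prod_{m\in M(\tau)}\bigl(1-e(z+m\cdot\tau)\bigr)^{(-1)^r\epsilon}.$$
The multiple Bernoulli polynomials are defined by $t^ke^{zt}/\prod_{j=1}^k(e^{\omega_jt}-1)=\sum_q B_{k,q}(z|\omega)t^q/q!$. Narukawa's main theorem [Na, Theorem 7] is
$$\prod_{j=1}^kG_{k-2}\Bigl(\frac z{\omega_j}\Big|\Bigl(\frac{\omega_l}{\omega_j}\Bigr)_{l\ne j}\Bigr)=e\Bigl(-\frac{B_{k,k}(z|\omega)}{k!}\Bigr).\tag{1}$$

The best previous extensions are the following.

* The case $k=3$ is due to Felder and Varchenko [FV]. Felder, Henriques, Rossi and Zhu [FHRZ] extended it to triples of rational linear forms.
* Winding [W] extended (1) to good rational cones.
* Morain extended (1) to all simplicial rational cones with shifts [M1], and then to all "well placed" families of linear forms [M2].

The left sides of these identities are boundaries. If the periods lie in a number field of degree $n$ with one complex place, there are also products of values of $G_{n-2}$ that are cycles modulo units but are not boundaries.

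* For $n=3$, Bergeron, Charollois and García [BCG] proved a Kronecker limit formula for such products, after smoothing by an auxiliary ideal. Gray [G] and Zhang [Z] proved that these cubic values are independent of an auxiliary choice.
* For $n\ge4$, the smoothed limit formula is part of a conjecture of Morain [M3, Conjecture 1], supported by computations in degrees 4 and 5.

### 1.2 All modular identities

Define
$$A(z|\tau)=\frac{B_{r+1,r+2}(z|\tau)}{(r+2)!}=\operatorname*{Res}_{t=0}\frac{e^{zt}}{t^2\prod_j(e^{\tau_jt}-1)},\qquad \|G_r(z|\tau)\|=|G_r(z|\tau)|\,e^{-2\pi A(\operatorname{Im}z|\operatorname{Im}\tau)}.$$
The function $A$ is homogeneous of degree one. The norm follows the hermitian structure of [FHRZ].

Consider any finite product
$$F(z)=\prod_{j=1}^kG_{r_j}\Bigl(\frac{z+c_j}{\omega_j}\Big|\tau^{(j)}\Bigr)^{n_j},\qquad n_j\in\mathbb Z .$$
The ranks, shifts and periods are arbitrary. After rotating $z$ and using $G_r(-z|-\tau)=G_r(z|\tau)^{-1}$, we may assume $\operatorname{Re}\omega_j>0$. Let $F^+$ be the same product with $P$ in place of $G_r$. Let $D(p)$ be the order of $F^+$ at $p$ if $\operatorname{Re}p\le0$, and $0$ otherwise. Put
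$$\nu(p)=\sum_{J\subset\{1,\dots,k\}}(-1)^{k-|J|}D\Bigl(p+\sum_{j\in J}\omega_j\Bigr).$$

**Theorem A.** *Suppose $F$ has no zeros or poles. Then $\nu$ has finite support, and*
$$F(z)=e\Bigl(-\frac1{k!}\sum_p\nu(p)B_{k,k}(z-p|\omega)\Bigr),\qquad \prod_{j=1}^k\Bigl\|G_{r_j}\Bigl(\frac{z+c_j}{\omega_j}\Big|\tau^{(j)}\Bigr)\Bigr\|^{n_j}=1 .$$

The hypothesis is necessary for $F$ to be the exponential of a polynomial. So Theorem A covers every identity of the shape (1). Formula (1) itself is the case where $\nu$ is the unit mass at $0$.

### 1.3 The modular identity modulo units

Let $K$ be a number field of degree $n=d+2\ge3$ with embeddings $x,\bar x,y_1,\dots,y_d$, the $y_k$ being real. Identify $V=K\otimes\mathbb R$ with $\mathbb C\times\mathbb R^d$, with its Euclidean norm and measure. Put $W=\ker x\subset V$.

Fix a lattice $L\subset K$ and $v\in K\setminus L$. Fix a finite-index subgroup $U\cong\mathbb Z^d$ of the totally positive units that preserves $v+L$. Put
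$$\zeta(s)=\sum_{\delta\in(v+L)/U,\ \text{all }y_k(\delta)>0}N(\delta)^{-s}.$$

**Cycles.** Write a real linear form on $V$ as $a=\operatorname{Re}(\overline{a^{(0)}}x)+\sum_{k\ge1} a^{(k)}y_k$. Put $Na=|a^{(0)}|^2a^{(1)}\cdots a^{(d)}$. A nonzero rational form has all coordinates nonzero, and $K^\times$ acts transitively on such forms by $ta=a\circ t^{-1}$.

Call a tuple of forms *admissible* if any $d$ or fewer entries are independent on $W$, and any $d+1$ entries are independent on $V$. Let $C_q$ be the free abelian group on admissible $(q+1)$-tuples of rational forms, with the usual boundary $\partial$. Coning with a generic form shows that $C_\bullet$ is a free $\mathbb Z[U]$-resolution of $\mathbb Z$.

Let $I_U$ be the augmentation ideal. A *$U$-cycle* is a chain $c=\sum n_\sigma\sigma\in C_d$ with $\partial c\in I_UC_{d-1}$.

Put $\ell(a)=(\log|a^{(k)}/a^{(0)}|)_{1\le k\le d}$. Under $\ell$, the group $U$ acts on $\mathbb R^d$ by a lattice $\Lambda$ of translations. Define
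$$\deg c=\frac1{d!\operatorname{covol}\Lambda}\sum_{\sigma=(a_0,\dots,a_d)}n_\sigma\det\bigl(\ell(a_1)-\ell(a_0),\dots,\ell(a_d)-\ell(a_0)\bigr).$$
Sending tuples to affine simplices is a map of free resolutions. Hence $\deg$ is the isomorphism $H_d(U,\mathbb Z)\cong H_d(\mathbb R^d/\Lambda)=\mathbb Z$. In particular, cycles of degree one exist, and cycles of degree zero lie in $\partial C_{d+1}+I_UC_d$.

**Products.** Let $\sigma=(a_0,\dots,a_d)$ be admissible, and put $\lambda_j=(-1)^j\det(a_l^{(k)})_{l\ne j,\,k\ge1}\neq0$. Let $\gamma$ span the line $\bigcap\ker a_j$. The form $\sum\lambda_ja_j$ vanishes on $W$ and on $\gamma$, so it is a nonzero multiple of $\operatorname{Im}(x/x(\gamma))$. Choose the sign of $\gamma$ so that this multiple is positive.

Choose $\alpha_j$ with $a_j(\alpha_j)>0$ and $a_l(\alpha_j)=0$ for $l\ne j$. We call $(\gamma,\alpha_0,\dots,\alpha_d)$ a *frame* of $\sigma$. Put $\tau_j=x(\alpha_j)/x(\gamma)$. Then $\operatorname{Im}\tau_j$ has the sign of $\lambda_j$.

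For rational $\sigma$, take $\gamma$ primitive in $L$, and $\alpha_j\in L$ with $a_j(\alpha_j)$ minimal. Let $\Pi$ be the set of points of $v+L$ whose coordinates in this frame lie in $[0,1)$. For embeddings $\varphi\neq\psi$ of $K$ put
$$G_\sigma(v)=\prod_{\delta\in\Pi}G_d\Bigl(\frac{x(\delta)}{x(\gamma)}\Big|\tau\Bigr),\qquad A_\sigma(\varphi,\psi)=\sum_{\delta\in\Pi}A\Bigl(\frac{\varphi(\delta)}{\varphi(\gamma)}-\frac{\psi(\delta)}{\psi(\gamma)}\Big|\Bigl(\frac{\varphi(\alpha_j)}{\varphi(\gamma)}-\frac{\psi(\alpha_j)}{\psi(\gamma)}\Bigr)_j\Bigr),$$
$$\beta_\sigma(v)=\frac1n\sum_{\psi\ne x}A_\sigma(x,\psi)\in x(K).$$
The products $G_\sigma$ are those of [FHRZ, M1]. They are finite and nonzero because $x$ does not vanish on $v+L$. Proper subfields of $K$ are totally real, so $\alpha_j/\gamma$ generates $K$ and the periods in $A_\sigma$ are nonzero.

Extend $G_\sigma$ and $\|G_\sigma\|$ multiplicatively to chains, and $A_\sigma$ and $\beta_\sigma$ additively.

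**Theorem B.** *There is $\Theta\in\mathbb C^\times$ such that, for every $U$-cycle $c$,*
$$G_c(v)=\mu_c\;e\bigl(-\beta_c(v)\bigr)\;\Theta^{\deg c}$$
*with $\mu_c$ a root of unity. Moreover $\|G_c(v)\|=|\Theta|^{\deg c}$, and*
$$\log|\Theta|^2=(-1)^{n-1}\zeta'(0).$$

Identities of Narukawa's type are the case $\deg c=0$. The number $\Theta$ is an analogue of a value of a Siegel function.

**Corollary C.** *Let $\mathfrak f\ne\mathcal O_K$ and $\mathfrak b$ be coprime integral ideals. Let $\zeta_{\mathfrak f}(\mathfrak b,s)$ be the partial zeta function of the narrow ray class of $\mathfrak b$.*

1. *Take $L=\mathfrak f\mathfrak b^{-1}$, $v=1$, and $U$ the totally positive units congruent to $1$ modulo $\mathfrak f$. Every $U$-cycle of degree $(-1)^{n-1}$ satisfies*
$$\zeta_{\mathfrak f}'(\mathfrak b,0)=\log\bigl|G_c(1)\,e(\beta_c(1))\bigr|^2 .$$
2. *Let $\mathfrak a$ be an integral ideal prime to $\mathfrak f$ and to the different, with $\mathcal O_K/\mathfrak a$ cyclic of order $N$. There are finitely many $z_j\in x(K)$ and $\tau^{(j)}\in x(K)^{n-1}$, constructed in §7, with*
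$$N\zeta'_{\mathfrak f}(\mathfrak b,0)-\zeta'_{\mathfrak f}(\mathfrak{ab},0)=\log\Bigl|\prod_j\frac{G_{n-2}(z_j|\tau^{(j)})^N}{G_{n-2}(Nz_j|N\tau^{(j)})}\Bigr|^2 .$$

Part 2 is the limit formula of [M3, Conjecture 1] for such $\mathfrak a$. We do not prove the algebraicity that is also conjectured there. Morain's precise conjecture selects the parameters by a recipe with several base points. We treat all $U$-cycles, and do not claim that this recipe always produces one.

To prove Theorem B we expand $\log|G_c(v)|$ in a Fourier series in $v$, and show that the coefficients sum to a multiple of $1/N\xi$ over each $U$-orbit. This strategy is modelled on Sczech's Eisenstein cocycle [S].

## 2. Proof of Theorem A

We use Narukawa's integral representation of the multiple sine function $S_k$ [Na, Proposition 2]. Put $E^\pm=S_k^{(-1)^k}\exp(\mp\pi iB_{k,k}/k!)$. For $0<\operatorname{Re}z<\sum\operatorname{Re}\omega_j$ the representation reads
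$$E^\pm(z)=\exp\int_{\mathbb R\pm i0}\frac{e^{zt}\,dt}{t\prod_j(e^{\omega_jt}-1)} .$$
Moving the contour to $\mathbb R\pm i\eta$ shows that $E^\pm(z)\to1$ as $\operatorname{Im}z\to\pm\infty$ on vertical lines of this strip. By the definition of $S_k$ through Barnes' gamma function, $E^\pm$ are meromorphic of finite order, with divisor
$$(-1)^k\sum_{m\in\mathbb Z_{\ge0}^k}[-m\cdot\omega]-\sum_{m\in\mathbb Z_{\ge1}^k}[m\cdot\omega].\tag{2}$$

Write $F=F^+/F^-$. The functions $F^\pm$ have finite order and tend to $1$ as $\operatorname{Im}z\to\pm\infty$, uniformly in vertical strips. By hypothesis they have the same divisor $S$. Hence $S$ has finite support in each vertical strip.

Let $\Delta$ be the product of the forward difference operators with steps $\omega_1,\dots,\omega_k$. The $j$-th factor of $F^+$ is $\omega_j$-periodic, so $\Delta S=0$. Thus $\nu=\Delta D=-\Delta(S-D)$ is supported in $-\sum\operatorname{Re}\omega_j<\operatorname{Re}p\le0$, and its support is finite. Inverting $\Delta$ on functions supported in a left or right half-plane gives
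$$D(p)=(-1)^k\sum_{m\ge0}\nu(p+m\cdot\omega),\qquad (S-D)(p)=-\sum_{m\ge1}\nu(p-m\cdot\omega).$$

By (2), the quotient $F^\pm(z)/\prod_pE^\pm(z-p)^{\nu(p)}$ has no zeros or poles. It has finite order, so it is the exponential of a polynomial. It tends to $1$ along a vertical half-line with small positive real part, so it equals $1$. Since $E^+/E^-=e(-B_{k,k}/k!)$, the first formula follows.

For the second formula, we show that the Fourier transform of $\log\|G_r(X+iY|\tau)\|$ vanishes near the origin of $\mathbb R^2$. This function is tempered, since $G_r$ is a quotient of entire functions of finite order. The substitution $(z,\tau_j)\mapsto(z-\tau_j,-\tau_j)$ inverts $G_r$ and negates $A$, so we may assume $b_j=\operatorname{Im}\tau_j>0$.

By periodicity in $X$, it suffices to treat the mean over $X$. Jensen's formula gives
$$\frac1{2\pi}\int_0^1\log|G_r|\,dX=\sum_{m\ge1}(Y-m\cdot b)_++(-1)^r\sum_{m\ge0}(-Y-m\cdot b)_+ .$$
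Put $R(t)=t^{-2}\prod(e^{b_jt}-1)^{-1}$. The two terms have Laplace transforms $R(t)$ on $\operatorname{Re}t>0$ and $-R(t)$ on $\operatorname{Re}t<0$. So the Fourier transform of their sum is the jump of $R$ across the imaginary axis. Likewise, the Fourier transform of $A(Y|b)$ is the jump of the principal part of $R$ at $0$. The two jumps agree near $0$, as required.

By the first formula, $\sum n_j\log\|G_{r_j}\|$ is a polynomial on $\mathbb R^2$. Its Fourier transform vanishes near $0$, so it is zero. ∎

*Recovering (1).* As in [Na], reduce to $\operatorname{Re}\omega_j>0$, and order the $\omega_j$ by increasing argument. The $j$-th factor of $F^+$ contributes $(-1)^{k+j-1}[-m\cdot\omega]$ for each $m\in\mathbb Z^k$ with $m_l<0$ for $l<j$ and $m_l\ge0$ for $l>j$. The sum over $j$ telescopes to (2), and the same happens for $F^-$. So the hypothesis holds and $\nu$ is the unit mass at $0$.

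## 3. Boundaries

Write $\Theta_c(v)=G_c(v)e(\beta_c(v))$. By homogeneity of $A$,
$$\log\|G_\sigma\|^2=\log|G_\sigma|^2+2\pi iA_\sigma(x,\bar x).\tag{3}$$

**Lemma 1.** *For every lattice $L\subset K$, $v\in K\setminus L$ and $b\in C_{d+1}$, we have $\|G_{\partial b}(v)\|=1$, and $\Theta_{\partial b}(v)$ is a root of unity.*

*Proof.* Keep the frames fixed. In $G_\sigma$, replace $x$ by a nearby $x'\in\operatorname{Hom}_{\mathbb Q}(K,\mathbb C)$, and replace $x'(\delta)$ by $z+x'(\delta)$. The divisor in $z$ is then $\sum_{\delta\in v+L}f_\sigma(\delta)[-x'(\delta)]$, with $f_\sigma$ as follows. Put $s_j=1$ if $a_j(\delta)\ge0$ and $s_j=-1$ otherwise, and put $\epsilon=\prod\operatorname{sgn}\lambda_j$. Then $f_\sigma(\delta)$ equals $(-1)^d\epsilon$ if all $\lambda_js_j>0$, equals $\epsilon$ if all $\lambda_js_j<0$, and equals $0$ otherwise.

Consider the simplex in $W^*$ with vertices $p_j=s_ja_j|_W$. Its faces avoid $0$. We have
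$$\sum_j\lambda_js_jp_j=0,\qquad \det(p_1-p_0,\dots,p_d-p_0)=\Bigl(\prod_j s_j\Bigr)\sum_j\lambda_js_j .$$
So $(-1)^df_\sigma(\delta)$ is the winding number of its boundary about $0$. Since $\partial^2=0$, we get $f_{\partial b}=0$. Theorem A therefore applies, and gives the first assertion.

Setting $z=0$ in Theorem A gives $G_{\partial b}=e(-Q(x'))$. Here $Q$ is a rational function defined over $\mathbb Q$, whose denominator is a product of factors $x'(\gamma)$. A priori $Q$ depends on $x'$, but there are only countably many candidates. By Baire's theorem and analytic continuation, one $Q$ works on a whole ball about $x$.

The norm identity of Theorem A and (3) give $Q(x')-Q(\overline{x'})=A_{\partial b}(x',\overline{x'})$ on this ball. Hence
$$Q(x')-Q(x'')=A_{\partial b}(x',x'')$$
as rational functions of two independent variables. Specializing gives $\beta_{\partial b}=Q(x)-\frac1n\sum_\psi Q(\psi)$, where $\psi$ runs over all embeddings. The last sum is a trace, hence rational. ∎

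For $t\in K^\times$, a frame of $t\sigma$ is
$$(\operatorname{sgn}(Nt)\,t\gamma,\ t\alpha_0,\dots,t\alpha_d).\tag{4}$$
So $G_{u\sigma}(v)=G_\sigma(v)$ and $A_{u\sigma}=A_\sigma$ for $u\in U$. By Lemma 1, $\|G_c(v)\|$ depends only on $\deg c$, and so does $\Theta_c(v)$ modulo roots of unity. This proves the first identity of Theorem B, with $\Theta=\Theta_c(v)$ for any $c$ of degree one.

From now on, $F_\sigma$ denotes either $-\log|\Theta_\sigma|^2$ or $-\log\|G_\sigma\|^2$. It remains to prove, in both cases and for one cycle of degree one, that
$$F_c(v)=(-1)^d\zeta'(0).\tag{5}$$

## 4. Fourier coefficients

Let $v$ vary over $V/L$. In both cases $F_\sigma$ is $-\log|G_\sigma|^2$ plus a fixed linear combination of the $A_\sigma(\varphi,\psi)$. It is continuous at $v$ if $a_j(v)\notin a_j(L)$ for all $j$.

For a form $\xi$, put
$$m=\xi(\gamma),\qquad l_j=\xi(\alpha_j),\qquad w_j=l_j-m\tau_j,\qquad J=|\det(\gamma,\alpha_0,\dots,\alpha_d)| .$$
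For $\xi$ in the dual lattice $L^\vee$, write the coefficient of $e(\xi(v))$ in the Fourier series of $F_\sigma$ as
$$\widehat F_\sigma(\xi)=\kappa\,\Phi_\sigma(\xi),\qquad \kappa=\frac{(-1)^d}{\pi(2\pi i)^d\operatorname{covol}L}.$$

**Lemma 2.** *The function $F_\sigma$ is integrable, and*
$$\Phi_\sigma(\xi)=\frac Jm\operatorname{Im}\frac1{w_0\cdots w_d}\qquad(m\neq0).\tag{6}$$
*Moreover:*

1. *$\Phi_\sigma(\xi)$ does not depend on $L$, so it is defined for all rational $\xi$. Also $\Phi_\sigma(0)=0$.*
2. *$\Phi_{t\sigma}(t\xi)=N(t)\Phi_\sigma(\xi)$ for $t\in K^\times$.*
3. *$\Phi_{\partial b}=0$ for $b\in C_{d+1}$.*
4. *$|\Phi_\sigma(\xi)|\ll(1+|m|)^{-1}\prod_j(1+|l_j|)^{-1}$ on $L^\vee$.*

*Proof.* Unfold to $\delta=\theta\gamma+\sum\theta_j\alpha_j$, with coordinates in $(0,1)^n$. This contributes the factor $J/\operatorname{covol}L$. For $z=\theta+\sum\theta_j\tau_j$, expanding the logarithms gives
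$$\log G_d(z|\tau)=\sum_{m\ne0}\frac{e(mz)}{m\prod_j(e(m\tau_j)-1)} .$$
The $m$-th term has $L^1$ norm $O(m^{-2})$ on the cube. The coefficient of the series at $(m,l)$ is $1/\bigl(m\prod_j(-2\pi iw_j)\bigr)$ for $m\ne0$, and zero for $m=0$. Taking $-2\operatorname{Re}$ of the series gives (6).

The terms $A_\sigma(\varphi,\psi)$ do not depend on $\theta$, so they contribute only when $m=0$. Put $b_j=\varphi(\alpha_j/\gamma)-\psi(\alpha_j/\gamma)$. Integrating under the residue that defines $A$, we find that for $m=0$ the number $\Phi_\sigma(\xi)$ is a fixed linear combination of the numbers
$$J\operatorname*{Res}_{t=0}\frac1{t^2\prod_j(b_jt-2\pi il_j)} .\tag{7}$$

Expressions (6) and (7) are unchanged when a frame vector is scaled by a positive rational, or when a multiple of $\gamma$ is added to $\alpha_j$. Also (7) vanishes at $l=0$. This proves 1.

Both expressions change sign with $\gamma$, so (4) gives 2.

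By Lemma 1, $F_{\partial b}$ vanishes on a dense set. It is continuous almost everywhere, so it vanishes almost everywhere. This proves 3.

For $m\ne0$ we have $|w_j|\gg|m|+|l_j|$. In (7), each factor with $l_j\ne0$ is $l_j^{-1}$ times a power series whose coefficients are bounded in $l_j$. This proves 4. ∎

## 5. Sums over orbits

**Proposition 3.** *For every $U$-cycle $c$ and every rational $\xi\ne0$,*
$$\sum_{u\in U}\Phi_c(u\xi)=\frac{\deg c}{N\xi}.$$

*Proof.* Fix a norm $\|u\|$ on $U\cong\mathbb Z^d$. Put $|u|_0=|x(u)|$ and $|u|_k=y_k(u)$. The form $\xi'=u^{-1}\xi$ satisfies $|\xi'^{(k)}|\asymp|u|_k$, so $|\xi'|$ grows exponentially in $\|u\|$. By Lemma 2(4), the sum converges absolutely. It equals $\sum_u\Phi_{uc}(\xi)$.

**Step 1: reduction to one $\xi$.** The quantity $N\xi\sum_u\Phi_{uc}(\xi)$ vanishes for $c\in\partial C_{d+1}+I_UC_d$. So it equals $\deg c$ times a function of $\xi$. It is invariant under $(c,\xi)\mapsto(tc,t\xi)$, and $\deg tc=\deg c$. Since $K^\times$ acts transitively, this function of $\xi$ is constant.

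We may therefore fix $c$ and then choose $\xi$. Scale the vectors $\gamma$ of the simplices of $c$ into $\mathcal O_K$. Take a prime $\mathfrak p$ of degree one containing none of them. Let $\xi:\mathcal O_K\to\mathbb Z$ be a linear lift of $\mathcal O_K\to\mathcal O_K/\mathfrak p$. Then
$$m=\xi(u\gamma)\ \text{ is a nonzero integer for all }u\in U\text{ and all these }\gamma.\tag{8}$$

**Step 2: real tuples.** Let $\sigma$ be a real admissible tuple. A form $\xi$ lies outside the span of any $d$ of its entries exactly when all $w_j\ne0$. In that case put
$$\Psi_\sigma(\xi)=J\sum_{j=0}^d\frac{\operatorname{Im}\tau_j}{w_0\cdots w_j\,\bar w_j\cdots\bar w_d}.\tag{9}$$
This is continuous in $(\sigma,\xi)$, and it telescopes to (6) when $m\ne0$. By density of rational data, $\Psi_{u\sigma}(u\xi)=\Psi_\sigma(\xi)$, and $\Psi_{\partial b}(\xi)=0$ whenever all terms are defined.

Let $\gamma_0=(\xi^{(0)}/|\xi^{(0)}|,0)\in V$ and $y_0=\operatorname{Im}(x/x(\gamma_0))$. Let $E$ be the real span of $y_0,\dots,y_d$. These forms are also a basis of
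$$\mathcal Y=(V^*\otimes\mathbb C)/\mathbb Cx,$$
and we use this basis to define determinants in $\mathcal Y$. For any admissible $\sigma$, evaluation on a frame gives
$$\xi=\sum_j w_j\,\frac{a_j}{a_j(\alpha_j)}\quad\text{in }\mathcal Y.\tag{10}$$

We shall move the infinite cycle $\sum_u uc$ first into $E$, and then onto the simplex $(y_0,\dots,y_d)$.

**Step 3: uniform general position.** We assign a form $b(a)\in E$ to each vertex $a$ of the translates $uc$. For $u\in U$ and $\sigma=(a_0,\dots,a_d)$ in $c$, write $\xi'=u^{-1}\xi$ and $b_j=u^{-1}b(ua_j)$. We claim that the choice can be made so that, uniformly in $u$ and $\sigma$, we have $|b_j|\asymp1$ and the following bounds in absolute value.

* **(a)** Any $d$ of $a_0,\dots,a_d,b_0,\dots,b_d$ have determinant $\gg1$ on $W$.
* **(b)** Any $d+1$ of $a_0,\dots,a_d,b_0,\dots,b_d,\xi'$ have determinant $\gg1$ in $\mathcal Y$.
* **(c)** Any $d$ of $y_0,\dots,y_d,b_0,\dots,b_d$, together with $\xi'$, have determinant $\gg\max_{k\notin I}|\xi'^{(k)}|$ in $\mathcal Y$. Here $I$ indexes the $y_k$ that are used.

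Each determinant is a multilinear function of the $b_j$ occurring in it. These range over $u^{-1}E$, which is obtained from $E$ by a rotation of the $x$-plane. So the norm of this multilinear function is comparable to the norm of the wedge product of the other entries.

Those wedge products satisfy the stated lower bounds. For (a), this is admissibility. For (b), the $a_j$ are a basis of $\mathcal Y$, and by (8) and (10) all coordinates of $\xi'$ in this basis are $\gg1$. For (c), the coordinates of $\xi'$ in the basis $(y_k)$ have absolute values $|\xi'^{(k)}|$.

Write each vertex as $ua^\circ$, with $a^\circ$ in a finite set of orbit representatives. We require $u^{-1}b(ua^\circ)$ to be a unit vector, and choose these unit vectors one at a time. Each variable occurs in a bounded number of the multilinear functions. For any one function, the unit vectors whose substitution reduces its norm below $\eta$ times its current norm have measure tending to $0$ with $\eta$, uniformly. So for a fixed small $\eta$, some choice loses at most a factor $\eta$ in every function involved. Each function has at most $d+1$ variables, and the claim follows.

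**Step 4: moving into $E$.** Put $c_R=\sum_{\|u\|\le R}uc$. Since $c$ is a $U$-cycle, $\partial c_R$ is a signed sum of $O(R^d)$ faces of simplices $u\sigma$ with $\|u\|\ge R-O(1)$. For two maps $p,q$ from vertices to forms, the prism operator
$$H(a_0,\dots,a_r)=\sum_j(-1)^j(pa_0,\dots,pa_j,qa_j,\dots,qa_r)$$
satisfies $\partial H+H\partial=q-p$. Thus, if $\Psi$ vanishes on $\partial Hc_R$, then
$$\Psi_{q(c_R)}(\xi)-\Psi_{p(c_R)}(\xi)=\Psi_{H\partial c_R}(\xi).\tag{11}$$

Take $p=\mathrm{id}$ and $q=b$. By (a) and (b), all terms are defined, so (11) holds. Transport a term of $H\partial c_R$ by $u^{-1}$. It then lies in a fixed compact set of admissible tuples. By (b) and (10), all its numbers $w_j$ at $\xi'$ are $\gg1$, and the largest is $\gg|\xi'|$. By (9), the term is $O(|\xi'|^{-1})$, which is exponentially small in $R$. Hence
$$\sum_u\Phi_{uc}(\xi)=\lim_{R\to\infty}\Psi_{b(c_R)}(\xi).$$

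**Step 5: moving to the coordinate simplex.** Let $\sigma$ be admissible with entries in $E$. Then $\sum\lambda_ja_j=(\det\sigma)y_0$. So we may take $\gamma=\operatorname{sgn}(\det\sigma)\gamma_0$ and $a_j(\alpha_j)=1$, which gives $J/m=1/(|\xi^{(0)}|\det\sigma)$. By (6), (10) and Cramer's rule,
$$\Psi_\sigma(\xi)=\frac{\operatorname{Im}T(\sigma,\xi)}{|\xi^{(0)}|},\qquad T(\sigma,\xi)=\frac{(\det\sigma)^d}{\prod_j\det(a_0,\dots,a_{j-1},\xi,a_{j+1},\dots,a_d)} .$$

Use this formula to define $\Psi$ on all tuples in $E$ with nonzero denominators. Put $\Psi=0$ on tuples with a repeated entry. The relation $\Psi_{\partial(\cdot)}=0$ persists: by continuity for tuples with distinct entries, and by alternation otherwise.

Let $q(a)=y_k$, where $k$ is an index maximizing $|a^{(k)}|$. We call $k$ the *label* of $a$. By (c), formula (11) holds with $p=b$ and this $q$.

If $k$ labels a vertex of $u\sigma$, then $|u|_k\ll\min_l|u|_l\le1$. So for large $\|u\|$, the index of the largest coordinate of $\xi'$ is not a label of $u\sigma$. By (c), for a term of $H\partial c_R$ without repetitions, all $d+1$ denominators are $\gg|\xi'|$ after transport by $u^{-1}$. Here we may leave the $y_k$ unchanged, because they are eigenvectors of $U$ in $\mathcal Y$ and $T$ is invariant under scaling the entries of $\sigma$.

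The numerator is $O(1)$. Undoing the transport multiplies $|T|$ by $\prod_{k=0}^d|u|_k\ll|\xi'|^d$. So each term is again $O(|\xi'|^{-1})$, and
$$\sum_u\Phi_{uc}(\xi)=\lim_{R\to\infty}\Psi_{q(c_R)}(\xi).$$

In $\mathcal Y$ we have $\xi=-i|\xi^{(0)}|y_0+\sum_{k\ge1}\xi^{(k)}y_k$. Hence $\Psi_{(y_0,\dots,y_d)}(\xi)=1/N\xi$. So $\Psi_{q(c_R)}(\xi)=n_R/N\xi$, where $n_R$ is the signed number of simplices of $c_R$ that carry all $d+1$ labels.

**Step 6: $n_R=\deg c$ for large $R$.** The map $h(t)=(1:e^{t_1}:\dots:e^{t_d})$ is an orientation-preserving diffeomorphism from $\mathbb R^d$ onto the open standard simplex. Extend $\ell$ affinely over simplices. The cycle $\ell(\sum_u uc)$ covers $\mathbb R^d$ with multiplicity $\deg c$. So for large $R$, the cycle $h\ell(\partial c_R)$ winds $\deg c$ times about the barycentre.

The image of $\partial c_R$ under the simplicial labelling map winds $n_R$ times about the barycentre. On each face of $\partial c_R$ there is an index that is not a label and for which the corresponding coordinate of $h\ell$ stays below $1/(d+1)$. So the straight-line homotopy between the two maps avoids the barycentre, and $n_R=\deg c$. ∎

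## 6. Proof of Theorem B

We sum the Fourier series of $F_c$ with a $U$-invariant convergence factor.

**Lemma 4.** *If $F_c$ is continuous at $v$, then*
$$F_c(v)=\lim_{s\to0^+}\sum_{\xi\in L^\vee\setminus0}\widehat F_c(\xi)\,e(\xi(v))\,|N\xi|^{-s},$$
*and the series converges absolutely for $s>0$.*

*Proof.* By Lemma 2(4), $\sum_{|\xi|\le R}|\widehat F_c(\xi)|\ll(\log R)^n$. Call $\xi$ *exceptional* if $|\xi^{(k)}|\le|\xi|^{1/2}$ for some $k$.

For a given simplex, $\xi^{(k)}$ is a linear combination of the integers $m,l_0,\dots,l_d$. All its coefficients are nonzero, since they are coordinates of nonzero rational forms. If $|\xi|\asymp R$, one of these integers is $\gg R$. Once the others are fixed, only $O(R^{1/2})$ values of it make $\xi$ exceptional. So the exceptional $\xi$ with $|\xi|\asymp R$ contribute $O(R^{-1/2}(\log R)^{n})$, and
$$\sum_{\xi\text{ exceptional}}|\widehat F_c(\xi)|<\infty .$$
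We always have $|N\xi|\gg1$, and $|N\xi|\ge|\xi|^{n/2}$ for the other $\xi$. Absolute convergence follows.

Choose smooth radial probability densities $\rho_0,\dots,\rho_d$ with small support on the factors of $V=\mathbb C\times\mathbb R^d$. Let $\rho_{k,t}$ be the probability density obtained by dilating $\rho_k$ by $t$. Put $s_0=2s$ and $s_k=s$ for $k\geq1$, and define
$$g_s=\bigotimes_{k=0}^d\ s_k\int_0^1\rho_{k,t}\,t^{s_k-1}dt .$$
This is a probability density with small support, and it concentrates at $0$ as $s\to0$. Since $F_c$ is bounded near $v$, the convolution $F_c*g_s$ is continuous at $v$, and $(F_c*g_s)(v)\to F_c(v)$.

For $r\ge1$ and small $s$,
$$s_k\int_0^1\hat\rho_k(tr)t^{s_k-1}dt=c_k(s)r^{-s_k}+O(r^{-1}),\qquad c_k(s)=s_k\int_0^\infty\hat\rho_k(t)t^{s_k-1}dt\to1 .$$
Put $C(s)=\prod c_k(s)$. The difference $\hat g_s(\xi)-C(s)|N\xi|^{-s}$ is $O(1)$ for exceptional $\xi$ and $O(|\xi|^{-1/2})$ otherwise, uniformly in $s$. For fixed $\xi$ it tends to $0$ as $s\to0$.

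So the Fourier series of $F_c*g_s$ converges absolutely and represents it at $v$. Dominated convergence and $\widehat F_c(0)=0$ finish the proof. ∎

The rational forms with $a(v)\notin a(L)$ make up a $U$-stable set. This set contains a coset of a finite-index sublattice of $L^\vee$, so it is Zariski dense. Admissible tuples of such forms therefore still form a free resolution of $\mathbb Z$. Choose a cycle $c$ of degree one made of them. Then $F_c$ is continuous at $v$.

Both $e(\xi(v))$ and $N\xi$ are constant on $U$-orbits. So Lemma 4 and Proposition 3 give
$$F_c(v)=\kappa\lim_{s\to0^+}Z^*(1+s),\qquad Z^*(s)=\sum_{\xi\in(L^\vee\setminus0)/U}\frac{\operatorname{sgn}(N\xi)\,e(\xi(v))}{|N\xi|^{s}} .\tag{12}$$

We now use Hecke's functional equation (see [Ne, Chapter VII, §§7–8]). For $I\subset\{1,\dots,d\}$ put
$$Z_I(s)=\sum_{\delta\in(v+L)/U}\frac{\prod_{k\in I}\operatorname{sgn}y_k(\delta)}{|N\delta|^{s}},\qquad \Gamma_I(s)=\pi^{-s}\Gamma(s)\,\Gamma_{\mathbb R}(s+1)^{|I|}\,\Gamma_{\mathbb R}(s)^{d-|I|},$$
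where $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. Since $0\notin v+L$, each $\Gamma_IZ_I$ is holomorphic at $s=0$. For the full set $I$,
$$\Gamma_I(s)Z_I(s)=\frac{(-i)^d}{\operatorname{covol}L}\,\Gamma_I(1-s)Z^*(1-s).$$
These statements are the Mellin transform of Poisson summation for $e^{-\pi|\delta|^2}\prod_{k\in I}y_k$, whose Fourier eigenvalue is $(-i)^{|I|}$.

Thus $Z_I$ vanishes at $0$ to order at least $1+d-|I|$. Since $\zeta=2^{-d}\sum_IZ_I$, we have $\zeta(0)=0$, and only the full set contributes to $\zeta'(0)$. For that set, $\Gamma_I(s)\sim1/s$ and $\Gamma_I(1)=\pi^{-d-1}$. Hence
$$\zeta'(0)=\frac{Z^*(1)}{\pi(2\pi i)^d\operatorname{covol}L}=(-1)^d\kappa\,Z^*(1).$$
Together with (12), this is (5). Theorem B is proved. ∎

## 7. Proof of Corollary C, and an example

With the data of part 1, we have $\zeta_{\mathfrak f}(\mathfrak b,s)=N(\mathfrak b)^{-s}\zeta(s)$ and $\zeta(0)=0$. So part 1 follows from Theorem B.

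For part 2, take a $\Lambda$-invariant triangulation of $\mathbb R^d$ in which the vertices of each simplex lie in different orbits. Order the orbits, and attach rational forms to the vertices $U$-equivariantly. For a generic choice, the sum of the oriented simplices modulo $\Lambda$ is a $U$-cycle $c$ of degree one.

The primes $\mathfrak p\mid\mathfrak a$ lie over distinct rational primes $p$ and have $K_{\mathfrak p}=\mathbb Q_p$. The $p$-adic forms vanishing on the line $K_{\mathfrak p}\subset K\otimes\mathbb Q_p$ make up a $U$-stable space of dimension $d+1$. For each such $p$, attach generic forms from this space to the vertices equivariantly. The forms of each simplex then have common kernel $K_{\mathfrak p}$.

By weak approximation, choose the generic rational forms $p$-adically close to these. The primitive vector $\gamma\in L$ of each simplex is then $p$-adically close to a generator of $L_{\mathfrak p}$. It follows that
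$$\mathfrak a^{-1}L=L+\mathbb Z\,\gamma/N .$$

Passing from $L$ to $\mathfrak a^{-1}L$ therefore replaces each argument $(z|\tau)$ by $(Nz|N\tau)$, and replaces $\beta_c$ by $N\beta_c$. The Bernoulli terms cancel in $\Theta_c(1;L)^N/\Theta_c(1;\mathfrak a^{-1}L)$. Apply part 1 to $\mathfrak b$ and $\mathfrak{ab}$, with the cycle $(-1)^{n-1}c$. Negative exponents are absorbed by $G_d(-z|-\tau)=G_d(z|\tau)^{-1}$. ∎

**Example.** Let $\varepsilon^3+3\varepsilon-1=0$ with $\operatorname{Im}\varepsilon>0$. Take $L=\mathbb Z[\varepsilon]$, $U=\langle\varepsilon\rangle$ and $v=(1+\varepsilon+\varepsilon^{-1})/3$. Define $a$ by $a(1)=a(\varepsilon^{-1})=0$ and $a(\varepsilon)=1$. The cycle $(a,\varepsilon a)$ has degree one and frame $(1,\varepsilon,\varepsilon^{-1})$. We may take
$$\Theta=G_1\Bigl(\frac{1+\varepsilon+\varepsilon^{-1}}3\Big|\varepsilon,\varepsilon^{-1}\Bigr)\,e\Bigl(\frac{\varepsilon^{-1}}{216}-\frac{\varepsilon}{72}\Bigr),$$
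and Theorem B gives $\zeta'(0)=\log|\Theta|^2\approx0.3407$.
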